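\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\kb}{\overline{k}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Osh}{\mathcal{O}}
\newcommand{\Esh}{\mathcal{E}}
\newcommand{\Fsh}{\mathcal{F}}
\newcommand{\Lsh}{\mathcal{L}}
\newcommand{\Msh}{\mathcal{M}}
\newcommand{\Wsh}{\mathcal{W}}
\newcommand{\hh}{\hat{h}}
\newcommand{\ve}{\varepsilon}
\newcommand{\size}{\operatorname{size}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title[Roth's theorem for families over abelian varieties]{Average heights, Morse inequalities, and Roth's theorem for arbitrary families over abelian varieties}
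\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a relatively ample line bundle $L$ on a variety $X$ fibred over an abelian variety $A$ we attach a divisor class $\mu(L)$ on $A$, which measures the average height of a fibre. We prove that algebraic points of $X$ lying over a group of finite rank are, off a proper closed subset, essentially never smaller than this average, and that they approximate a subscheme only at the further cost given by the McKinnon--Roth constant of the generic fibre. Neither the degree of the point nor the height of the moving target is restricted. We deduce that N\'eron's comparison of heights on curves extends to covers of abelian varieties, and we find an asymptotic formula for the first minimum of the fibres of any vector bundle on $A$.
\end{abstract}

\maketitle

\section{Introduction}

McKinnon and Roth \cite{MR} showed that Roth's theorem is a statement about positivity. On any projective variety over a number field $k$, the height needed to approach a point $x$ is bounded below, off a proper subvariety, in terms of a volume invariant $\beta_x(L)$, and hence in terms of the Seshadri constant. In their theorem the variety and the target are fixed. The theory of moving targets \cite{V2,RV1} lets the targets vary, provided that their height is negligible beside that of the approximating point.

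We remove this proviso for families parametrized by a group of finite rank in an abelian variety. The resulting inequality has a second geometric term, which is of interest even when there is nothing to approximate.

\hd{The invariant $\mu(L)$.}
Let $\pi\colon X\to A$ be a surjection from a projective variety to an abelian variety, with generic fibre $X_\eta$ of dimension $r$. For a relatively ample $L$ put
$$\mu(L)=\frac{\pi_*\bigl(c_1(L)^{r+1}\bigr)}{(r+1)\,(L^r\cdot X_\eta)}\in \operatorname{Pic}(A)_\QQ .$$
In a flat family, $h_{\mu(L)}(Q)$ is the normalized height of the fibre over $Q$, up to a bounded function. By Zhang's inequalities \cite{Z}, that fibre has points whose height is at most about $h_{\mu(L)}(Q)$. These inequalities do not prevent every fibre from having much smaller points.

\hd{Examples.}
\begin{itemize}
\item[(a)] If $r=0$, then $\mu(L)=\pi_*c_1(L)/\deg\pi$.
\item[(b)] If $X=\PP(\Esh)$ and $L=\Osh(1)$, then $\mu(L)=c_1(\Esh)/\rk\Esh$.
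\item[(c)] If $X\subset A\times\PP^{r+1}$ is defined by a form of degree $e$ whose coefficients are sections of $M$, then $\mu(\Osh(1))=M/((r+1)e)$.
\end{itemize}

\hd{The approximation theorem.}
Let $\Gamma\subset A(\kb)$ have finite rank, and let $|Q|=\hh(Q)^{1/2}$ be a N\'eron--Tate norm. We allow parameters in the cone
$$\Gamma_\delta=\{Q\in A(\kb) : \operatorname{dist}(Q,\Gamma\otimes\RR)\leq\delta|Q|\},$$
which contains all division points of $\Gamma$. (Such cones appear in \cite{E2}.) For a subscheme $Y\subset X$, let $\beta(L,Y)$ be the McKinnon--Roth constant computed on $X_\eta$. Let $\Lambda_{Y,v}(P)$ be the $v$-adic proximity to $Y$ of the conjugate of $P$ farthest from $Y$; for a rational point this is the usual local height. Finally, $h$ is an ample height on $X$.

\hd{Theorem (\ref{thm:main}):} {\em Let $S$ be a finite set of places, let $Y_v\subsetneq X$ be closed subschemes, and let $0\leq b_v\leq\beta(L,Y_v)$ be real numbers, for $v\in S$. Given $\ve>0$, there are $\delta>0$, $C$, and a proper closed subset $Z\subset X$ such that
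$$h_L(P)\geq h_{\mu(L)}(\pi P)+\sum_{v\in S}b_v\Lambda_{Y_v,v}(P)-\ve h(P)-C$$
for all $P\in X(\kb)\setminus Z$ with $\pi P\in\Gamma_\delta$.}

\medskip
If $Y_v$ is a rational section $x$, one may take $b_v=\frac{r}{r+1}\epsilon_x(L|_{X_\eta})$, the constant of \cite{MR}; see Corollary \ref{cor:roth}. If $Y_v$ does not dominate $A$, then $b_v$ is arbitrary, and one recovers Faltings's approximation theorem \cite[Theorem 2]{F}. The next two results use only the case $S=\emptyset$.

\hd{N\'eron theorems.}
On a curve, the height attached to a line bundle is asymptotically determined by its degree \cite{N}. In higher dimension nothing of the kind holds for all algebraic points. Over $\Gamma_\delta$ it does hold, with the degree replaced by the pushforward to $A$.

\hd{Theorem (\ref{thm:neron}, ``N\'eron type''):} {\em If $\pi$ is generically finite and $L$ is any line bundle, then for suitable $\delta$ and $C$
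$$\Bigl|h_L(P)-\frac{1}{\deg\pi}\,h_{\pi_*c_1(L)}(\pi P)\Bigr|\leq\ve\hh(\pi P)+C$$
for all $P$ over $\Gamma_\delta$ outside a proper closed subset.}

\medskip
Thus all the roots of a geometrically irreducible polynomial over $k(A)$ specialize to numbers of nearly the same height, whether or not the specialized polynomial is irreducible.

\hd{Vector bundles.}
For a vector bundle $\Esh$ on $A$, let $m_\Esh(Q)$ be the infimum of the heights of the rank one quotients of the fibre $\Esh_Q$. This arithmetic minimum is accounted for by quotients of $\Esh$ itself.

\hd{Theorem (\ref{thm:bundles}):} {\em Given $\ve>0$, there are $\delta$, $C$, and finitely many torsion-free quotients $\Fsh$ of $\Esh$ such that
$$\Bigl|m_\Esh(Q)-\min_\Fsh \frac{\hh_{c_1(\Fsh)}(Q)}{\rk\Fsh}\Bigr|\leq\ve\hh(Q)+C$$
for all $Q\in\Gamma_\delta$ outside a proper closed subset of $A$.}

\hd{Earlier work, and limits of the results.}
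For a constant family and constant targets, the approximation theorem goes back to Faltings--W\"ustholz \cite{FW} and \cite{MR}, and for subschemes to \cite{RW,RV2}. On tori, the subspace theorem has long been used to treat $S$-units as parameters; see \cite{BCZ,CZ}.

When $\pi$ is birational, Theorem \ref{thm:neron} is a bound for greatest common divisors, which for rational points Silverman \cite{S2} derived from Vojta's conjecture. The preprint \cite{Bl} proves this bound on abelian surfaces by the Faltings--Vojta method. It also reports that general proofs of Vojta's conjecture have been announced. We use none of these results. For rational points, both that bound and Theorem \ref{thm:schmidt} below are instances of Vojta's conjecture, and we claim no priority for such instances. Our theorems concern arbitrary polarized families and points of unbounded degree, with no discriminant term, a range in which the conjecture makes no prediction.

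Since they hold for algebraic points, our theorems cannot prove the local form of the Bombieri--Lang conjecture which motivates \cite{MR}. They are also ineffective.

\hd{Remarks on the proof.}
We follow the method of Vojta \cite{V1} and Faltings \cite{F}, working on $X^m$ with $m$ points whose images have almost the same direction in $A(\kb)\otimes\RR$. The line bundle we need on $X^m$ is in general not nef. However, its horizontal curvature is governed by a mean of $m$ independent random Hermitian forms with expectation $\mu(L)$. If $\mu(L)$ is ample, the law of large numbers and Demailly's Morse inequality \cite{D1} then supply many sections. Demailly combined these two tools in the same spirit on jet spaces \cite{D2}. A second use of the law of large numbers, as in \cite{FW}, imposes the vanishing along the targets.

\hd{Organization of the paper.}
The invariants are defined in \S\ref{sec:inv}, and \S\ref{sec:taylor} contains two lemmas on power series. We construct the auxiliary section in \S\ref{sec:aux} and prove the main theorem in \S\ref{sec:main}. The applications occupy \S\ref{sec:roth} and \S\ref{sec:bundles}.

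\hd{Notation and Conventions.}
Line bundles are written additively. The abelian variety $A/k$ has dimension $g\geq1$, and $\Theta$ is a very ample symmetric bundle on it. We write $\hh_M$ for the quadratic part of the canonical height of $M$, and $\hh=\hh_\Theta$.

For a place $v$ of $k$, the absolute value of $\CC_v$ extends the standard one on $\QQ$, and $n_v=[k_v:\QQ_v]/[k:\QQ]$. If $y$ is defined over a finite extension $k'$ of $k$, then $\langle f_v(y)\rangle$ denotes the sum over $v$ of $n_v$ times the mean of $f_v(\sigma y)$ over the $k$-embeddings $\sigma\colon k'\to\CC_v$. The letter $C$ denotes a constant, and $c_v$ a family of nonnegative constants, zero for almost all $v$. Both may change from line to line.

Metrics are adelic: up to factors $e^{\pm c_v}$, they are quotients of the maximum metrics given by generating sections. Heights are logarithmic, with $h_L(P)=-\langle\log\|\xi\|_v\rangle$ for $0\neq\xi\in L_P$. For a nonzero section $s$ over $k$ we put $\size(s)=\sum_v n_v\log\sup\|s\|_v$. For a closed subscheme $Y$ with Weil functions $\lambda_{Y,v}\geq0$ on $X(\CC_v)$ (see \cite{S1}), we put
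$$\Lambda_{Y,v}(P)=n_v\min_\sigma\lambda_{Y,v}(\sigma P).$$
This is $O(h(P))$ off $Y$, where we normalize $h\geq1$. If $k$ is enlarged, the sum of the new $\Lambda_{Y,w}$ over $w\mid v$ is at least $\Lambda_{Y,v}$, so we may enlarge $k$ freely in the proofs. A sequence is {\em generic} if each proper closed subset contains only finitely many of its terms.

\section{The invariants $\mu(L)$ and $\beta(L,Y)$}\label{sec:inv}

From now on $X$ is a geometrically irreducible projective variety of dimension $n=g+r$, the map $\pi\colon X\to A$ is surjective, and $K=k(A)$. We often omit $\pi^*$.

\begin{definition}
A line bundle $L$ on $X$ is {\em admissible} if it is $\pi$-ample over an open set $A^\circ\subset A$ whose complement has codimension at least two. We then put $\deg L=(L^r\cdot X_\eta)$ and
$$\mu(L)=\frac{\pi_*(c_1(L)^{r+1})}{(r+1)\deg L}.$$
\end{definition}

The class $\mu(L)$ depends only on the restriction of $L$ over $A^\circ$.

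\begin{definition}
For a closed subscheme $Y\subsetneq X$ with ideal $\mathcal I$, put
$$\beta(L,Y)=\liminf_{D\to\infty}\frac{\sum_{j\geq1}\dim_K H^0(X_\eta,\mathcal I^j(DL))}{D\,\dim_KH^0(X_\eta,DL)}.$$
This is $\infty$ if $Y$ misses $X_\eta$.
\end{definition}

For an integer $q\geq1$ and $M\in\operatorname{Pic}(A)$, the definitions and the projection formula give
\begin{equation}\label{eq:scale}
\mu(qL+M)=q\mu(L)+M,\qquad \beta(qL+M,Y)\geq q\beta(L,Y).
\end{equation}

Call a subvariety of $X$ {\em horizontal} if it dominates $A$, and {\em vertical} otherwise. The {\em strata} of a simple normal crossings divisor are the components of the intersections of its components, together with $X$ itself.

\begin{definition}
The data $(X,L,(Y_v)_{v\in S})$ are {\em prepared} if the following hold.
\begin{itemize}
\item[(a)] $X$ is smooth, $L+c_0\Theta$ is globally generated and big for some $c_0$, and $\mu(L)$ is ample.
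\item[(b)] The $Y_v$ are divisors, and for some very ample effective divisor $\Delta$ on $A$ the support $E$ of $\pi^*\Delta+\sum Y_v$ has simple normal crossings. Each stratum of $E$ has a $k$-point.
\item[(c)] The vertical components of $E$ lie over $\Delta$, and every stratum cut out by horizontal components is horizontal.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:prepare}
Let $L$ be admissible and $\ve>0$ rational. After enlarging $k$, there are a birational morphism $\psi\colon\widetilde X\to X$, an integer $q\geq1$, and an effective divisor $F$ such that
$$\widetilde L=q\bigl(\psi^*L-\mu(L)+\ve\Theta\bigr)-F$$
and the $\psi^{-1}Y_v$ are prepared, with $\beta(\widetilde L,\psi^{-1}Y_v)\geq q\beta(L,Y_v)$.
\end{lemma}

\begin{proof}
Choose $q$ clearing denominators and such that $qL$ is relatively very ample over $A^\circ$. Take a log resolution of the $Y_v$ and of the base ideal of $\pi^*\pi_*(qL)\to qL$, and let $F$ be the divisor given by that ideal. Then $\widetilde L$ is relatively generated, and it defines a birational map on the generic fibre. Since $F$ lies over $A\setminus A^\circ$, we have $\mu(\widetilde L)=q\ve\Theta$. This gives (a).

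Choose $\Delta$ containing the images of all vertical strata of $\sum Y_v$, and resolve further over $\Delta$. A stratum cut out by horizontal components lies in no other component of $E$. It therefore does not lie over $\Delta$, and so it is horizontal. This gives (c), and (b) after enlarging $k$. The last assertion follows from \eqref{eq:scale}, because sections on $X_\eta$ pull back injectively and the volume is a birational invariant.
\end{proof}

\section{Taylor expansions}\label{sec:taylor}

Let $V$ be a smooth, projective, geometrically irreducible variety over $k$. A {\em chart} is an affine open set $U\subset V$ with \'etale coordinates $z=(z_l)$. We fix generators $f_j$ of $\Osh(U)$ and write $|y|=\max(1,\max_j|f_j(y)|)$ for $y\in U(\CC_v)$. The first lemma is a form of Eisenstein's theorem.

\begin{lemma}\label{lem:chart}
Fix finitely many metrized line bundles on $V$, trivialized on $U$. There are $C$ and $c_v$ such that, for every $v$ and $y\in U(\CC_v)$, the map $z$ has an analytic inverse through $y$ on the open polydisc of radius $e^{-c_v}|y|^{-C}$ about $z(y)$. On the image of this polydisc, the logarithm of the norm of each trivializing section varies by at most $c_v$.
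\end{lemma}

\begin{proof}
The differences of the $z_l$ generate the ideal of the diagonal of $U\times U$ modulo its square. Hence the increments from $y$ satisfy equations
$$\Delta f_j=\sum_l a_{jl}(y)\,\Delta z_l+p_j(y;\Delta f),$$
where the $p_j$ are fixed polynomials over $\Osh(U)$ with no terms of degree less than two. All the coefficients here are bounded by some $B=e^{c_v}|y|^C$. Solving by iteration bounds the coefficient of $(\Delta z)^\kappa$ in $\Delta f_j$ by $(e^{c_v}B^2)^{|\kappa|}$. This gives the inverse.

Up to $e^{\pm c_v}$, each norm is a ratio of two maxima, each taken over finitely many regular functions with no common zero on $U$. By the Nullstellensatz such a maximum is at least $e^{-c_v}|y|^{-C}$ at $y$. After increasing the constants in the radius, it therefore changes on the polydisc by a factor at most $2$ if $v$ is infinite, and not at all if $v$ is finite.
\end{proof}

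\begin{lemma}\label{lem:norm}
Let $H$ be generated by sections $x_0,x_1,\dots$, with the maximum metric, and suppose that $x_0$ does not vanish on $U$. For each $m$ there is a $C$ with the following property. Every nonzero section $\sigma$ of $D_1H\boxplus\dots\boxplus D_mH$ on $V^m$ divides, on $U^m$, a nonzero polynomial $F\in k[z^{(1)},\dots,z^{(m)}]$ with
$$\deg_{z^{(i)}}F\leq CD_i,\qquad h(F)\leq C\Bigl(\max(0,\size\sigma)+\sum D_i\Bigr).$$
In particular, for any monomial order, the least monomial $(\Delta z)^\kappa$ of $\sigma$ at any point of $U^m$ satisfies $|\kappa^{(i)}|\leq CD_i$.
\end{lemma}

\begin{proof}
Choose $0\neq\varphi\in k[z]$ such that each $\varphi x_j/x_0$ is integral over $k[z]$. Put $f=\sigma\prod_i(\varphi/x_0)_i^{D_i}$, where the subscript indicates the $i$-th factor. For every absolute value on $k(V^m)$ which is trivial on $k$ we have
$$|f|\leq\prod_i\max_j|\varphi x_j/x_0|_i^{D_i}.$$
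Thus $f$ is integral over the polynomial ring. Let $F$ be its norm. Then $F/f$ is also integral, and so it is regular on $U^m$. The absolute values extending the degree in $z^{(i)}$ give the bound on degrees. At general $\CC_v$-points over the unit polydisc we have $|f|\leq e^{c_v\sum D_i}\sup\|\sigma\|_v$, and this bounds the coefficients of $F$. The last claim holds because least monomials multiply.
\end{proof}

\noindent{\bf Remark.} For $m=1$, the statements about degrees hold on a smooth integral projective variety over any field of characteristic zero, with the same proof.

\section{The auxiliary section}\label{sec:aux}

In this section the data are prepared, and $0<b_v<\beta(L,Y_v)$ for $v\in S$. Let $m,R,N,a_1,\dots,a_m$ be positive integers, and put
$$d_i=a_i^2,\qquad D_i=Nd_i,\qquad |d|=\sum d_i,\qquad |D|=\sum D_i.$$
With a subscript $i$ denoting pullback from the $i$-th factor of $X^m$, define
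$$\Msh^\pm=\sum_{i<j}(a_i\pi_i\pm a_j\pi_j)^*\Theta,\qquad \Lsh=R\Msh^-+\sum_i d_iL_i.$$
We rigidify $\Theta$ and give it the canonical metric. The theorem of the cube then gives an isometry \cite[\S9.5]{BG}
\begin{equation}\label{eq:cube}
\Msh^-+\Msh^+\cong 2(m-1)\sum_i d_i\Theta_i.
\end{equation}
No constant below depends on the $a_i$ or on $N$, although the meaning of ``$N$ large'' may depend on the $a_i$. Put $\chi=\Theta^g/g!$ and $w_0=\chi\deg L/r!$.

\begin{proposition}\label{prop:morse}
There is a $c_1>0$ such that, for $m$ large, $R$ large in terms of $m$, and all $a_i$,
$$\liminf_{N\to\infty}\frac{h^0(X^m,N\Lsh)}{\prod D_i^{\,n}}\geq c_1\,w_0^m\,(Rm)^{g(m-1)}.$$
\end{proposition}

\begin{proof}
Work over $\CC$. Let $\omega$ be the invariant K\"ahler form in $c_1(\Theta)$. Let $\theta\in c_1(L)$ be such that $\theta+c_0\omega$ is pulled back from a Fubini--Study form by the map given by $L+c_0\Theta$. On a dense Zariski open set, $\pi$ is a submersion and $\theta+c_0\omega>0$. At a point $x$ of this set, the $\theta$-orthogonal complement of the tangent space of the fibre is identified with $\operatorname{Lie}A$. There $\theta$ restricts to a Hermitian form $q(x)\geq-c_0$, which we regard as a matrix by means of $\omega$.

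The measure $\nu=\theta^r\wedge\omega^g/(r!\,g!)$ is positive, of mass $w_0$. We regard $q$ as a random matrix for the law $\nu/w_0$. If $\alpha$ is an invariant $(g-1,g-1)$-form on $A$, then
$$\theta^{r+1}\wedge\alpha=(r+1)\,\theta^r\wedge q(x)\wedge\alpha$$
at $x$. Hence $\EE q$ represents $\mu(L)$, and is positive definite.

Let $e_j$ be the $j$-th elementary symmetric function of the eigenvalues. Then $e_j(q+c_0)\nu$ is a constant multiple of the smooth form $(\theta+c_0\omega)^{r+j}\wedge\omega^{g-j}$. The $j\times j$ minors of a nonnegative matrix are bounded by its $e_j$. Thus all minors of $q+c_0$, and so all minors of $q$, are integrable.

Put $\bar q=\frac1m\sum_i q(x_i)$ on $X^m$. As $m\to\infty$, we have $\bar q\to\EE q$ in probability. Expand $e_j(\bar q+c_0)$ multilinearly. The terms with a repeated index are a proportion $O(1/m)$ of all terms, and they have bounded expectation, since they are sums of products of minors of independent matrices. Therefore $\EE\,e_j(\bar q+c_0)\to e_j(\EE q+c_0)$. These variables are nonnegative, so by Scheff\'e's lemma they converge in $L^1$. It follows that $\det\bar q\to\det\EE q$ in $L^1$. Writing $\operatorname{ind}$ for the number of negative eigenvalues, we obtain for large $m$
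\begin{equation}\label{eq:lln}
\EE\bigl[\det\bar q\,;\ \operatorname{ind}\bar q\leq1\bigr]>c_1:=\tfrac12\det\EE q.
\end{equation}

The class of $\Lsh$ contains the form $\Xi=R\sum_{i<j}(a_i\pi_i-a_j\pi_j)^*\omega+\sum d_i\theta_i$, which is positive along the fibres. After rescaling the $i$-th tangent space by $a_i$, its horizontal part is
$$q_R=Rm(1-\Pi)+\operatorname{diag}\bigl(q(x_1),\dots,q(x_m)\bigr),$$
where $\Pi$ is the orthogonal projection of $(\operatorname{Lie}A)^m$ onto the diagonal. So $\Xi$ has the same index as $q_R$, and $\Xi^{mn}/(mn)!=\prod d_i^{\,n}\cdot\det q_R\cdot\nu^{\otimes m}$. Demailly's inequality \cite{D1} states that
$$h^0(N\Lsh)\geq\frac{N^{mn}}{(mn)!}\int_{\{\operatorname{ind}\Xi\leq1\}}\Xi^{mn}-o(N^{mn}).$$
The limit in the proposition is therefore at least $w_0^m\,\EE[\det q_R;\ \operatorname{ind}q_R\leq1]$.

Now $\det q_R$ is a polynomial in $Rm$ of degree at most $g(m-1)$. Its coefficients are integrable, and the coefficient in that degree is $\det\bar q$. Where $\det\bar q\neq0$, the index of $q_R$ equals that of $\bar q$ for large $R$. Dominated convergence and \eqref{eq:lln} finish the proof.
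\end{proof}

\hd{Vanishing conditions.}
Take a product of $m$ strata of $E$, and give a nonnegative weight to each component of the $E_i$ containing it. This defines a monomial valuation $\nu$. Its value on a section is the least weight of a monomial in the Taylor expansion at any point of the product, in coordinates adapted to $E$. Let $\Wsh\subset H^0(X^m,N\Lsh)$ be the space of sections $s$ with
\begin{equation}\label{eq:val}
\nu(s)\geq m\,b_v\min_i D_i\,\nu(Y_{v,i})\qquad\text{for all }v\in S
\end{equation}
and all monomial $\nu$. Every real valuation which is trivial on the constants dominates the monomial valuation with the same values on the components of the $E_i$. So \eqref{eq:val} then holds for all such valuations.

\begin{lemma}\label{lem:functionals}
Suppose that $Y_v$ has a horizontal component. There is an integer $C_1$ such that each space $V_D=H^0(X_\eta,DL)$ has a $K$-basis $(e_\alpha)$, with integer weights $0\leq j(\alpha)\leq C_1D$, for which
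\begin{itemize}
\item[(a)] the $e_\alpha$ with $j(\alpha)\geq j$ span $H^0(X_\eta,DL-jY_v)$, and
\item[(b)] the members of the dual basis extend to maps $\pi_*(DL)\to C_1D\,\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
On each component of $Y_{v,\eta}$ choose a closed point $\Sigma$, with residue field $K'$. Choose \'etale coordinates $z_1,\dots,z_r$ over $K$ at $\Sigma$, with $z_1$ an equation of the component, and a local generator $e$ of $L$. Consider the functionals
$$s\longmapsto\operatorname{Tr}_{K'/K}\bigl(a\cdot\partial^\kappa(s/e^D)|_\Sigma\bigr),\qquad|\kappa|\leq CD,$$
where $a$ runs through a $K$-basis of $K'$. By the remark after Lemma \ref{lem:norm}, applied to the lexicographic order, they detect the order of $s$ along each component. So the subspaces in (a) are cut out by nested subsets of these functionals, and are zero for $j>CD$. We can thus select from them a basis of $V_D^*$ whose dual satisfies (a).

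There is an effective divisor $G$ on $X$, not containing $\Sigma$, which bounds the zeros of $e$ and the poles of the $\partial/\partial z_l$. Each derivation maps $\Osh(jG)$ to $\Osh((j+2)G)$. For a local section $s$ of $\pi_*(DL)$, the poles of $\partial^\kappa(s/e^D)$ are therefore bounded by $CD\,G$. The normalization of the closure of $\Sigma$ is generically finite over $A$. On it, $G$ and the poles of the $a$ are bounded by the pullback of a divisor in some $|C\Theta|$. Taking traces gives (b).
\end{proof}

\begin{proposition}\label{prop:dim}
There are $m\geq2$, $R$, and $c_2>0$ such that $\dim\Wsh\geq c_2\prod D_i^{\,n}$ for all $a_i$ and all large $N$.
\end{proposition}

\begin{proof}
We impose two kinds of conditions.

{\em Horizontal conditions.} For each $v$ such that $Y_v$ has a horizontal component, fix $b'_v$ with $b_v<b'_v<\beta(L,Y_v)$. Expand $s$ in the tensor products $e_{\alpha_1}\otimes\dots\otimes e_{\alpha_m}$ of the bases of $V_{D_1},\dots,V_{D_m}$. We require the coefficient to vanish whenever $\sum j(\alpha_i)/D_i<mb'_v$.

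The numbers $j(\alpha)/D$ are bounded, and the lower limit of their mean is $\beta(L,Y_v)$. By Chebyshev's inequality, we are discarding a proportion at most $C/m$ of the tuples. By Lemma \ref{lem:functionals}(b), each coefficient is a section of the ample bundle $NR\Msh^-+C_1\sum D_i\Theta_i$ on $A^m$. By Riemann--Roch this bundle has
$$\chi^m\,C_1^g\,(Rm+C_1)^{g(m-1)}\prod D_i^{\,g}$$
independent sections. Since $\dim V_D\sim D^r\deg L/r!$, for large $N$ the number of conditions is at most
$$\frac Cm\,w_0^m\,(Rm+C_1)^{g(m-1)}\prod D_i^{\,n},$$
with $C$ independent of $m$ and $R$. Fix $m>g$ so large that Proposition \ref{prop:morse} applies, that $C/m<c_1/2$, and that
\begin{equation}\label{eq:m}
(1-1/m)(mb'_v-gC_1)\geq mb_v.
\end{equation}

{\em Vertical conditions.} Choose $C_0\geq1$ such that the vertical part of each $Y_v$ is at most $C_0\pi^*\Delta$, and a positive integer $C_2\geq C_0m^2b_v$ for all $v\in S$. For each set $I$ of $g+1$ indices, we require $s$ to vanish on the scheme $\bigcap_{i\in I}C_2D_i\Delta_i$.

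The structure sheaf of this scheme has a filtration by $\prod_{i\in I}C_2D_i$ line bundles $-\sum j_i\Delta_i$ on $\bigcap_{i\in I}\Delta_i$. Fix an ample $H_0$ with $H_0-L$ globally generated. By \eqref{eq:cube}, each of these bundles, twisted by $N\Lsh$, injects into $\sum D_i(H_0+2Rm\Theta)_i$. Moreover
$$(H_0+2Rm\Theta)^n=O(R^g),\qquad (H_0+2Rm\Theta)^{n-1}\cdot\pi^*\Delta=O(R^{g-1}).$$
So for large $N$ there are at most $CR^{g(m-1)-1}\prod D_i^{\,n}$ vertical conditions, with $C$ independent of $R$.

If $R$ is large, Proposition \ref{prop:morse} now leaves at least $c_2\prod D_i^{\,n}$ sections satisfying all the conditions. We check that such an $s$ satisfies \eqref{eq:val}. Put $\rho=\min_iD_i\nu(Y_{v,i})$, and call $i$ {\em near} if $C_0D_i\nu(\Delta_i)\geq\rho/m$. If more than $g$ indices are near, the vertical conditions give
$$\nu(s)\geq C_2\rho/(mC_0)\geq mb_v\rho.$$
This is always the case when $Y_v$ is vertical.

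Otherwise, let $\nu'\leq\nu$ be obtained by setting the weights of the vertical components to zero. Its centre dominates $A^m$, so it is trivial on $k(A^m)$. For each $i$ which is not near, $D_i\nu'(Y_{v,i})\geq(1-1/m)\rho$. The horizontal conditions therefore give $\nu'(s)\geq(1-1/m)\rho\,(mb'_v-gC_1)$, and \eqref{eq:m} applies.
\end{proof}

We fix these $m$ and $R$; constants may now depend on them. Choose a very ample $H$ such that both $H+L$ and $G=H-L-2R(m-1)\Theta$ are globally generated. By \eqref{eq:cube},
$$\sum d_iH_i-\Lsh=R\Msh^++\sum d_iG_i.$$
Fix generating sections of $\Theta$ and of $G$. Choose a generator of $\Theta$ for each pair $i<j$ and a generator of $G$ for each $i$, pull them back, and multiply their $R$-th and $d_i$-th powers respectively. These products form a set $\mathcal T$ of generators of $\sum d_iH_i-\Lsh$. Its cardinality is bounded independently of the $a_i$, and everywhere on $X^m$
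\begin{equation}\label{eq:tau}
e^{-c_v|d|}\leq\max_{\tau\in\mathcal T}\|\tau\|_v\leq e^{c_v|d|}.
\end{equation}
In the same way, $\Lsh+\sum d_iH_i$ has a nonzero section $\tau_0$ with $\|\tau_0\|_v\leq e^{c_v|d|}$.

\begin{proposition}\label{prop:siegel}
For all $a_i$ and all large $N$, there is a nonzero $s\in\Wsh$ with $\size(s)\leq C|D|$.
\end{proposition}

\begin{proof}
As in \cite{F}, represent $s$ by the sections $\sigma_\tau=s\tau^N$ of $\sum D_iH_i$, for $\tau\in\mathcal T$. Write each in a basis of monomials in the coordinates of $H$. There are at most $C\prod D_i^{\,n}$ unknown coefficients. A tuple $(\sigma_\tau)$ comes from a section $s$ exactly when the sections
$$\bigl(\sigma_\tau\,\tau'^N-\sigma_{\tau'}\,\tau^N\bigr)\tau_0^N$$
of $3\sum D_iH_i$ vanish. By Lemma \ref{lem:norm}, this can be tested on the Taylor coefficients with $|\kappa^{(i)}|\leq CD_i$ at one fixed $k$-point.

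Fix also a $k$-point on each product of strata. Then $s\in\Wsh$ exactly when no $\sigma_\tau$ contains, at any of these points, a monomial violating \eqref{eq:val} for some choice of weights. By Lemma \ref{lem:norm}, applied to orders refining the weights, it is again enough to test the monomials with $|\kappa^{(i)}|\leq CD_i$.

By Lemma \ref{lem:chart} and Cauchy's inequality, the coefficients of all these linear equations are bounded at $v$ by $e^{c_v|D|}$. By Proposition \ref{prop:dim}, the rank of the system is at most $C\dim\Wsh$. Siegel's lemma \cite[\S2.9]{BG} gives a nonzero solution of height at most $C|D|$, and \eqref{eq:tau} converts this into the bound for $\size(s)$.
\end{proof}

\section{An approximation theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $L$ be admissible, $\Gamma\subset A(\kb)$ a group of finite rank, and $S$ a finite set of places. For $v\in S$ let $Y_v\subsetneq X$ be a closed subscheme and $b_v$ a real number with $0\leq b_v\leq\beta(L,Y_v)$. For every $\ve>0$ there are $\delta>0$, $C$, and a proper closed subset $Z\subset X$ such that
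$$h_L(P)\geq h_{\mu(L)}(\pi P)+\sum_{v\in S}b_v\Lambda_{Y_v,v}(P)-\ve h(P)-C$$
for all $P\in X(\kb)\setminus Z$ with $\pi P\in\Gamma_\delta$.
\end{theorem}

Two preliminaries come before the proof. The {\em index} of a polynomial in $m$ blocks of variables at a point, with respect to $(D_i)$, is the least value of $\sum|\kappa^{(i)}|/D_i$ over the monomials in its Taylor expansion there. We use the product theorem in the following form.

\begin{theorem}[Faltings {\cite[\S3]{F}}; see also \cite{E1,Re}]\label{thm:product}
Given $m\geq2$, $e\geq1$, and $\vartheta>0$, there is a $c$ with the following property. Let $F\neq0$ be a polynomial over $\kb$ in $m$ blocks of $e$ variables, of degree at most $D_i$ in the $i$-th block, where $D_i/D_{i+1}\geq c$. Suppose that $F$ has index greater than $\vartheta$ at an algebraic point $(u_1,\dots,u_m)$. Then for some $i$ there is a polynomial $G\neq0$ over $\kb$ with
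$$G(u_i)=0,\qquad\deg G\leq c,\qquad D_i\,h(G)\leq c\Bigl(h(F)+\sum D_j\Bigr).$$
\end{theorem}

The usual statement gives a proper subvariety through $u_i$ with bounds of this shape; one obtains $G$ from its Chow form. A generic sequence can still lie on such subvarieties, because their heights are allowed to grow. The next lemma isolates the parameters responsible for this.

\begin{lemma}\label{lem:param}
Let $(P_i)$ be a generic sequence in $X(\kb)$ with $h_i=h(P_i)\to\infty$. After passing to a subsequence and enlarging $k$, there are a surjection $p\colon V\to X$ from a smooth, projective, geometrically irreducible variety, a generic sequence of lifts $y_i\in V(\kb)$ of height $O(h_i)$, and a transcendence basis $(t,u)=(t_1,\dots,t_f,u_1,\dots,u_e)$ of $k(V)$, such that
\begin{itemize}
\item[(a)] $h(t(y_i))=o(h_i)$, and
\item[(b)] for each $c$ there is a $\theta>0$ such that, for large $i$, no nonzero polynomial over $\kb$ of degree at most $c$ and height at most $\theta h_i$ vanishes at $u(y_i)$.
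\end{itemize}
\end{lemma}

\begin{proof}
Consider all varieties dominating $X$, together with generic lifts of height $O(h_i)$ of a subsequence. The functions $\varphi$ with $h(\varphi(y_i))=o(h_i)$ form a subfield of $\kb(V)$. Choose the data so that the transcendence degree $e$ of $\kb(V)$ over this subfield is least. Let $t$ be a transcendence basis of the subfield, and complete it by $u$.

If (b) fails, then along a subsequence there are relations $G_i(u(y_i))=0$ of bounded degree and height $o(h_i)$. We may assume that one fixed coefficient of $G_i$ equals $1$, and that the pairs $(y_i,G_i)$ are generic in an irreducible variety $V'$. This variety dominates $V$, and the coefficients of $G$ belong to its subfield. Over that subfield, $\kb(V')$ is algebraic once $u$ is adjoined, and $u$ is algebraically dependent. This contradicts minimality. Finally, we may replace $V$ by any birational model.
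\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\Lambda_{Y_v,v}$ and $\hh\circ\pi$ are $O(h)$, we may discard the $v$ with $b_v=0$, decrease the other $b_v$ slightly, and apply Lemma \ref{lem:prepare}. As $h_F$ is bounded below off $F$, it then suffices to prove the inequality for prepared data with $b_v<\beta(L,Y_v)$, and with the term $h_{\mu(L)}$ omitted.

Suppose that this inequality fails. There are only countably many closed subsets over $\kb$, so we find a generic sequence $(P_i)$ with $Q_i=\pi P_i\in\Gamma_{1/i}$ which violates it with $C=i$. Necessarily $h_i=h(P_i)\to\infty$. After passing to a subsequence,
\begin{equation}\label{eq:contra}
\frac{h_L(P_i)}{h_i}\to\ell,\qquad\frac{\Lambda_{Y_v,v}(P_i)}{h_i}\to\ell_v,\qquad\ell<\sum_{v\in S}b_v\ell_v.
\end{equation}
The vectors $Q_i/\sqrt{h_i}$ are bounded and approach the finite-dimensional space $\Gamma\otimes\RR$. So we may also assume that they form a Cauchy sequence.

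\hd{Step 1: charts.}
Apply Lemma \ref{lem:param}. After blowing up, $t$ is a morphism $V\to\PP^f$ and $p^{-1}E$ has simple normal crossings. We omit $p^*$ from the notation. Choose a principal open set $B=\{\varphi\neq0\}\subset\mathbb A^f$ over which $V$ and all the strata are smooth, and put
$$\Phi_v(t)=\log\max\bigl(1,|t_1|,\dots,|t_f|,|\varphi(t)|^{-1}\bigr).$$
Cover $t^{-1}B$ by finitely many charts with coordinates $(t,z)$, on each of which $H$ is trivial and every $Y_v$ is defined by a monomial in $z$. Each $\CC_v$-point $y$ over $B$ lies in one of these charts with
\begin{equation}\label{eq:cover}
\log|y|\leq C\Phi_v(t(y))+c_v.
\end{equation}
Indeed, $\log|y|$ is bounded by a multiple of the Weil function of the complement of the chart, and the minimum of these Weil functions belongs to a subscheme supported over $\PP^f\setminus B$.

Fix one further chart $U\subset t^{-1}B$, with coordinates $(t,u)$, which misses $E$ and a coordinate hyperplane of $H$. We may assume that all $y_i$ lie in $U$.

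\hd{Step 2: the points.}
Let $0<\vartheta<1$. The constants $C$ and $c_v$ below do not depend on $\vartheta$ or on the points. Choose $m$ terms of the sequence, renamed $y_1,\dots,y_m$, so far out and with ratios $h_{i+1}/h_i$ so large as will be required in terms of $\vartheta$. Then take $T$ very large and put $a_i=\lfloor\sqrt{T/h_i}\rfloor$. As $T\to\infty$,
\begin{equation}\label{eq:limits}
\frac{d_ih_i}{T}\to1,\qquad\frac{|a_iQ_i-a_jQ_j|}{\sqrt T}\to\Bigl|\frac{Q_i}{\sqrt{h_i}}-\frac{Q_j}{\sqrt{h_j}}\Bigr|.
\end{equation}
Take $N$ large, and pull back to $V^m$ the section $s$ of Proposition \ref{prop:siegel}.

\hd{Step 3: a nonzero Taylor coefficient.}
Let $W_i$ be the connected component through $y_i$ of the geometric fibre of $t$. Put $W=\prod W_i$ and $y=(y_1,\dots,y_m)$. Order the functions $t_l^{(i)}-t_l(y_i)$. Divide $s$ by the largest possible power of the first, restrict to the component of its zero locus containing $W$, and continue with the others. All these loci are smooth and irreducible over $B^m$. We obtain an exponent $\kappa$ and a nonzero section $s'$ of $N\Lsh$ on $W$. At every point of $W$ and in each of our charts, the lexicographically least term of $s$ as a series in $\Delta t$ is $(\Delta t)^\kappa s'$.

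Apply Lemma \ref{lem:norm} on $U$ to a nonzero product $s\tau^N$. It gives a polynomial $F(t,u)$ divisible by $s$, of degrees at most $CD_i$ and height at most $C|D|$. Let $F'(u)$ be its lexicographically least coefficient in $\Delta t$. Then $s'$ divides $F'$ near $y$, and
$$|\kappa^{(i)}|\leq CD_i,\qquad h(F')\leq C\sum_jD_j\bigl(1+h(t(y_j))\bigr).$$

Suppose that $F'$ had index greater than $\vartheta$ at $u(y)$ with respect to $(D_i)$. Apply Theorem \ref{thm:product} with degrees $CD_i$ and index $\vartheta/C$. By \eqref{eq:limits}, it gives for some $i$ a polynomial $G$ vanishing at $u(y_i)$ with
$$\deg G\leq c,\qquad h(G)\leq c\,h_i\max_j\frac{1+h(t(y_j))}{h_j},$$
where $c$ depends on $\vartheta$ but not on the points. For points far enough out, this contradicts Lemma \ref{lem:param}. Hence $s'$ has index at most $\vartheta$ at $y$.

Order the monomials in $\Delta u$ by index and then lexicographically. The least term of $s'$ at $y$ has the form $\xi\,(\Delta u)^\iota$, where
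$$0\neq\xi\in(N\Lsh)_y,\qquad|\iota^{(i)}|\leq\vartheta D_i.$$

\hd{Step 4: local estimates.}
Fix a place $v$ and a $k$-embedding $\kb\to\CC_v$. Put
$$M_v=\log\sup\|s\|_v+\sum_iD_i\bigl(C\Phi_v(t(y_i))+c_v\bigr).$$
We claim that, for every $y'\in W(\CC_v)$ with no coordinate on $E$,
\begin{equation}\label{eq:sprime}
\log\|s'(y')\|_v\leq M_v-m\,b_v\min_iD_i\lambda_{Y_v,v}(y'_i).
\end{equation}
Here and below the last term is omitted if $v\notin S$.

Choose a chart satisfying \eqref{eq:cover} at each $y'_i$, and let $\rho_i$ be the radius given by Lemma \ref{lem:chart}. Choose $\tau\in\mathcal T$ of largest norm at $y'$. Let $\phi$ be the function representing $s\tau^N$ in the trivialization of $\sum D_iH_i$, scaled to have norm one at $y'$. On the product of the polydiscs, $|\phi|\leq e^{c_v|D|}\sup\|s\|_v$. Keep $z=z(y')$ fixed and apply Cauchy's inequality to the coefficient of $(\Delta t)^\kappa$. Since $|\kappa^{(i)}|\leq CD_i$, this gives \eqref{eq:sprime} without its last term.

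For $v\in S$ we first improve the bound for $\phi$ on the slice $z=z(y')$. Let $\prod_lz_{il}^{n_{il}}$ be the equation of $Y_v$ in the $i$-th chart. Let $J$ be the set of pairs $(i,l)$ with $n_{il}>0$ and $|z_{il}(y')|<\rho_i/4$. For these pairs put
$$w_{il}=\log\frac{\rho_i}{4|z_{il}(y')|}.$$
Expand $\phi$ about zero in the variables of $J$, on discs of radius $\rho_i/2$. Apply \eqref{eq:val} to the monomial valuation with weights $w$. It shows that every monomial $z^\alpha$ which occurs satisfies
$$w\cdot\alpha\geq\Omega:=m\,b_v\min_iD_i\sum_{l:\,(i,l)\in J}n_{il}w_{il}.$$
Summing the series gives $|\phi|\leq2^{|J|}e^{-\Omega}\sup|\phi|$ on the slice. Since
$$\sum_{l:\,(i,l)\in J}n_{il}w_{il}\geq\lambda_{Y_v,v}(y'_i)-C\Phi_v(t(y_i))-c_v,$$
the claim \eqref{eq:sprime} follows.

Now use Lemma \ref{lem:chart} in the chart $U$ at the points $y_i$, keeping $t$ fixed. The resulting polydisc maps into $W$. On it each $\lambda_{Y_v,v}$ varies by at most $c_v$, because the canonical section of $\Osh(Y_v)$ is a trivialization on $U$. Cauchy's inequality for $s'\tau^N$, with $\tau$ of largest norm at $y$, yields
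\begin{equation}\label{eq:xi}
\log\|\xi\|_v\leq M_v+C\vartheta\sum_iD_i\log|y_i|-m\,b_v\min_iD_i\lambda_{Y_v,v}(y_i).
\end{equation}

\hd{Step 5: the product formula.}
Apply $\langle\,\cdot\,\rangle$ to \eqref{eq:xi} and divide by $N$. We have $\size(s)\leq C|D|$, $\langle\log|y_i|\rangle\leq Ch_i$, and $\langle\Phi_v(t(y_i))\rangle\leq C(1+h(t(y_i)))$. The result is
\begin{multline*}
R\sum_{i<j}|a_iQ_i-a_jQ_j|^2+\sum_id_ih_L(P_i)\\
\geq m\sum_{v\in S}b_v\min_id_i\Lambda_{Y_v,v}(P_i)-C\sum_id_i\bigl(1+h(t(y_i))+\vartheta h_i\bigr).
\end{multline*}
Divide by $mT$. By \eqref{eq:limits} and the Cauchy property, for points far enough out and $T$ large we get
$$\ell\geq\sum_{v\in S}b_v\ell_v-C\vartheta.$$
As $\vartheta$ is arbitrary, this contradicts \eqref{eq:contra}.
\end{proof}

\section{Roth and N\'eron theorems}\label{sec:roth}

We keep $\Gamma$ fixed. An inequality involving $\ve$ and $C$ will be said to hold {\em generically over $\Gamma$} if, for every $\ve>0$, there are $\delta>0$ and $C$ such that it holds at all algebraic points over $\Gamma_\delta$ outside a proper closed subset.

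\begin{corollary}[Roth type]\label{cor:roth}
Suppose that $L$ is admissible and that $X_\eta$ is geometrically integral of dimension $r\geq1$. For $v\in S$, let $Y_v$ be the closure of a point $x_v\in X_\eta(K)$, and let $\epsilon_v$ be the Seshadri constant of $L|_{X_\eta}$ at $x_v$. Then, generically over $\Gamma$,
$$\frac r{r+1}\sum_{v\in S}\epsilon_v\,\Lambda_{Y_v,v}(P)\leq h_L(P)-h_{\mu(L)}(\pi P)+\ve h(P)+C.$$
\end{corollary}

\begin{proof}
We argue as in \cite[\S4]{MR}. Let $e$ be the multiplicity of $X_\eta$ at $x_v$, and put $\gamma_0=(\deg L/e)^{1/r}$. Vanishing to order $j$ at $x_v$ imposes at most $ej^r/r!+O(j^{r-1})$ conditions. Hence
$$\beta(L,Y_v)\geq\int_0^{\gamma_0}\bigl(1-(\gamma/\gamma_0)^r\bigr)\,d\gamma=\frac r{r+1}\gamma_0.$$
Finally $\gamma_0\geq\epsilon_v$ by \cite[Proposition 5.1.9]{Laz}.
\end{proof}

\begin{theorem}[N\'eron type]\label{thm:neron}
Suppose that $\pi$ is generically finite, and let $L$ be any line bundle on $X$. Then, generically over $\Gamma$,
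$$\Bigl|h_L(P)-\frac1{\deg\pi}\,h_{\pi_*c_1(L)}(\pi P)\Bigr|\leq\ve\hh(\pi P)+C.$$
\end{theorem}

\begin{proof}
The map $\pi$ is finite outside a subset of codimension two in $A$, so both $L$ and $-L$ are admissible. Apply Theorem \ref{thm:main} to each, with $S=\emptyset$. Since $\pi^*\Theta$ is big, $h\leq C(\hh\circ\pi+1)$ off a proper closed subset.
\end{proof}

\begin{corollary}
Let $s_0,\dots,s_e$ be sections of a line bundle $M$ on $A$, where $e\geq1$. Suppose that the form $\sum s_jx^jy^{e-j}$ defines a geometrically integral divisor in $A\times\PP^1$. Then, generically over $\Gamma$, every root $\alpha\in\PP^1(\kb)$ of its specialization at $Q$ satisfies
$$\bigl|h(\alpha)-h_M(Q)/e\bigr|\leq\ve\hh(Q)+C.$$
\end{corollary}

\begin{proof}
Take $X$ to be that divisor and $L=\Osh_{\PP^1}(1)$, so that $\pi_*c_1(L)=M$.
\end{proof}

\noindent{\bf Remark.} Some restriction on $\pi P$ is needed. Let $X$ be the blowup of an abelian surface at a point, and $L$ the exceptional divisor, so that $\mu(L)=0$. On the smooth members of a very ample linear system on $X$, the ratio $h_L/(\hh\circ\pi)$ tends to a fixed positive number as the height grows.

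\section{Vector bundles}\label{sec:bundles}

Let $\Esh$ be a vector bundle on $A$, and $\PP(\Esh)$ its space of rank one quotients. Let $m_\Esh(Q)$ be the infimum of $h_{\Osh(1)}$ on the algebraic points of the fibre over $Q$. For a nonzero torsion-free sheaf put $\mu(\Fsh)=c_1(\Fsh)/\rk\Fsh$.

\begin{theorem}\label{thm:bundles}
For each $\ve>0$ there are $\delta>0$, $C$, a proper closed subset $Z\subset A$, and finitely many nonzero torsion-free quotients $\Fsh$ of $\Esh_{\kb}$, such that
$$\bigl|m_\Esh(Q)-\min_\Fsh\hh_{\mu(\Fsh)}(Q)\bigr|\leq\ve\hh(Q)+C\qquad\text{for all }Q\in\Gamma_\delta\setminus Z.$$
\end{theorem}

\begin{proof}
After a twist, $\Esh\otimes\Theta^{-1}$ is globally generated. Then $\Osh(1)$ is ample. For every torsion-free quotient, $c_1(\Fsh)$ is effective, and hence nef.

We begin with an upper bound for $m_\Esh$. On a birational model of $A$, a given $\Fsh$ becomes, modulo torsion, a locally free quotient of $\Esh$. The absolute Siegel lemma \cite{RT,Z} says that each of its fibres has a rank one quotient whose height is at most the height of the determinant divided by the rank, plus a constant. Apply Theorem \ref{thm:neron} to the determinant. Since $h_M=\hh_M+O(|Q|+1)$ for every $M$, we get
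$$m_\Esh(Q)\leq\hh_{\mu(\Fsh)}(Q)+\ve\hh(Q)+C$$
generically over $\Gamma$.

For the lower bound, apply Theorem \ref{thm:main} to $\PP(\Esh)$ with $S=\emptyset$, then to the horizontal components of the exceptional set, and so on. Put the images of the vertical components into $Z$. We obtain finitely many horizontal subvarieties $X_j$, with classes $\mu_j=\mu(\Osh(1)|_{X_j})$, such that
\begin{equation}\label{eq:lower}
m_\Esh(Q)\geq\min_j\hh_{\mu_j}(Q)-\ve\hh(Q)-C
\end{equation}
on $\Gamma_\delta\setminus Z$. It remains to compare the $\mu_j$ with slopes of quotients.

Let $\mathcal C$ be the cone dual to the nef cone of $A$. First let $\gamma\in\mathcal C$ be a positive multiple of $H^{g-1}$, with $H$ an ample bundle, and let $\Fsh$ be the last Harder--Narasimhan quotient of $\Esh$ for $H$. By the Mehta--Ramanathan theorem \cite{MeR}, on a general complete intersection curve of large degree, $\Fsh$ restricts to a quotient of least slope. Over that curve, $\Osh(1)-\mu(\Fsh)$ is therefore nef \cite[\S6.4]{Laz}. Its top self-intersection on the part of $X_j$ over the curve is nonnegative, which says that
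$$\gamma\cdot\mu(\Fsh)\leq\gamma\cdot\mu_j\qquad\text{for every }j.$$

Such classes are dense in $\mathcal C$. Indeed, for $\gamma$ in the interior, the function $\gamma\cdot H-\log(H^g)$ has a minimum on the real ample cone, because $H^g$ vanishes on its boundary. At the minimum, $\gamma$ is proportional to $H^{g-1}$.

Given any $\gamma\in\mathcal C$, choose a nearby class $\gamma'$ of the above kind with $\gamma'-\gamma\in\mathcal C$. Since $\mu(\Fsh)$ is nef, the quotient belonging to $\gamma'$ satisfies
$$\gamma\cdot\mu(\Fsh)<\min_j\gamma\cdot\mu_j+\ve.$$
This condition is open in $\gamma$. So finitely many quotients suffice on the compact slice $\gamma\cdot\Theta=1$ of $\mathcal C$. For non-torsion $Q$, the functional $M\mapsto\hh_M(Q)/\hh(Q)$ lies in this slice. Thus for every $Q$
$$\min_\Fsh\hh_{\mu(\Fsh)}(Q)\leq\min_j\hh_{\mu_j}(Q)+\ve\hh(Q).$$
Together with \eqref{eq:lower} and the upper bound, this proves the theorem with $2\ve$ in place of $\ve$.
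\end{proof}

We end with the form of the subspace theorem contained in Theorem \ref{thm:main}. It has the shape of Vojta's inequality, without a discriminant term.

\begin{theorem}[Schmidt type]\label{thm:schmidt}
Let $X=\PP(\Esh)$, where $\rk\Esh=r+1\geq2$. For $v\in S$, let $G_{v,0},\dots,G_{v,r}$ be effective divisors which restrict to linearly independent hyperplanes on $X_\eta$. Then, generically over $\Gamma$,
$$\sum_{v\in S}\sum_{j=0}^r\Lambda_{G_{v,j},v}(P)+h_{K_X}(P)\leq\ve h(P)+C.$$
\end{theorem}

\begin{proof}
The bundle $L=-K_X=\Osh(r+1)-\det\Esh$ is admissible, and $\mu(L)=0$. If the inequality fails, there is a generic sequence of counterexamples $P_i$ over $\Gamma_{1/i}$ with $h(P_i)\to\infty$. We may assume that $h_L(P_i)/h(P_i)\to\ell$ and $\Lambda_{G_{v,j},v}(P_i)/h(P_i)\to\ell_{v,j}$, where $\ell<\sum\ell_{v,j}$.

Take a large integer $q$. For each $j$ with $\ell_{v,j}>0$ put $q_{v,j}=\lceil q/\ell_{v,j}\rceil$, and let $Y_v$ be the scheme-theoretic intersection of the divisors $q_{v,j}G_{v,j}$. Discard $v$ if there is no such $j$. Then $\liminf\Lambda_{Y_v,v}(P_i)/h(P_i)\geq q$.

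The monomials of degree $(r+1)D$ in the equations of the $r+1$ hyperplanes form a basis of $H^0(X_\eta,DL)$, and each exponent has mean $D$. The monomial with exponents $\kappa_j$ lies in the power $\sum_j\lfloor\kappa_j/q_{v,j}\rfloor$ of the ideal of $Y_v$. So $\beta(L,Y_v)\geq\sum_j1/q_{v,j}$, and Theorem \ref{thm:main} gives $\ell\geq\sum_{v,j}q/q_{v,j}$. Letting $q\to\infty$ gives a contradiction.
\end{proof}

\end{document}
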